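\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spn}{\operatorname{span}}

\title{Product-free subsets of the finite symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group. We say that $A\subset G$ is product-free if the equation $gh=k$ has no solution in $A$. Babai and S\'os asked how large such a set can be. We answer this question, up to an absolute constant, for $Sp_{2n}(q)$ and $PSp_{2n}(q)$ with $q$ odd and $n$ large: the maximal density has order $q^{1-n}$. Gowers's upper bound for these groups has order $q^{-n/3}$, and Kedlaya's lower bound has order $q^{1/2-n}$, so neither is sharp. The proof uses the dual pairs $(Sp,O)$ to isolate the permutation representation on vectors in the Plancherel formula of $G$, and then restricts that representation to the Jacobi group.
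\end{abstract}

\section*{Introduction}

A subset $A$ of a group is called \emph{product-free} if there are no $g,h,k\in A$ with $gh=k$. Given a finite group $G$, let $\beta(G)$ be the largest density $|A|/|G|$ of such a set. For nontrivial abelian groups $\beta(G)\geq 2/7$, and its exact value was found by Green and Ruzsa \cite{GR}. The problem of estimating $\beta(G)$ in general was raised by Babai and S\'os \cite{BS}. Kedlaya \cite{K1} and Gowers \cite{Go} proved, respectively, the two inequalities
\[
c\,m^{-1/2}\leq \beta(G)\leq d^{-1/3},
\]
where $m$ is the least index of a proper subgroup and $d$ is the least dimension of a nontrivial irreducible representation. The question of closing this gap is discussed in \cite{K2}.

For the alternating groups the gap has been closed. Eberhard \cite{Eb} showed that Kedlaya's bound is correct up to logarithmic factors, and Keevash, Lifshitz and Minzer \cite{KLM} determined the extremal sets. Much less is known for groups of Lie type. Evra, Kindler and Lifshitz \cite{EKL} have shown that a product-free subset of $SL_n(q)$ is very small unless it concentrates on a coset of the stabilizer of some vectors or covectors. For $Sp_{2n}(q)$ with $q$ odd there is an additional difficulty: the oscillator representation gives $d=(q^n-1)/2$, which is only about the square root of $m$. For these groups the inequalities above read
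\[
c\,q^{1/2-n}\leq \beta(Sp_{2n}(q))\leq C\,q^{-n/3},
\]
and we know of no better bounds in the literature. Our main result gives the correct order of magnitude.

\begin{maintheorem}\label{thm:A}
There exist absolute constants $C$ and $n_0$ with the following property. If $q$ is an odd prime power, $n\geq n_0$, and $G$ is $Sp_{2n}(q)$ or $PSp_{2n}(q)$, then
\[
\tfrac16\,q^{1-n}\leq \beta(G)\leq C\,q^{1-n}.
\]
\end{maintheorem}

Observe that $\beta(G)$ exceeds Kedlaya's bound by a factor of order $\sqrt q$. Theorem \ref{thm:A} is a consequence of the next two statements, since a product-free subset of $PSp_{2n}(q)$ pulls back to one of the same density in $Sp_{2n}(q)$.

\begin{maintheorem}\label{thm:B}
There exist absolute constants $C,c>0$ and $n_0$ with the following property. If $q$ is odd, $n\geq n_0$, and $A\subset G=Sp_{2n}(q)$ has density $\alpha\geq Cq^{1-n}$, then $gh=k$ has at least $c\,\alpha^3|G|^2$ solutions in $A$.
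\end{maintheorem}

\begin{maintheorem}\label{thm:C}
If $q$ is odd and $n\geq5$, then $Sp_{2n}(q)$ has a product-free subset $A=-A$ of density at least $q^{1-n}/6$.
\end{maintheorem}

We will now outline the proof of theorem \ref{thm:B}. The number of solutions is a sum over the irreducible representations of $G$. At density $Cq^{1-n}$, Gowers's argument handles exactly those that have rank at least three with respect to the Siegel parabolic. The others come from dual pairs $(G,O(U))$ with $\dim U\leq 2$ (section \ref{sec:small}). In section \ref{sec:moments} we estimate the moments of their matrix coefficients. These estimates show that anisotropic spaces $U$ do not matter, and leave only the permutation representation on vectors (section \ref{sec:trace}). They also settle the case of a set that is sparse in every coset of a vector stabilizer (section \ref{sec:global}). The opposite case is treated in sections \ref{sec:jacobi} and \ref{sec:structured}, by restriction to that stabilizer. Section \ref{sec:main} combines the two cases, and section \ref{sec:construction} proves theorem \ref{thm:C}.

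Several ideas are taken from earlier work. The reduction to a permutation representation, the separation of its large matrix entries, and the use of positivity to bound negative terms come from \cite{Eb} and \cite{KLM}. The moment estimate in the split case is a form of global hypercontractivity, in the sense of \cite{KLLM} and \cite{EKL}. The description of invariant vectors by maximal isotropic subspaces goes back to Howe, and is used systematically in \cite{GNW}. The construction in theorem \ref{thm:C} refines that of \cite{K1}.

A feature of the symplectic case is that the Fourier transform commutes with $G$. Each large matrix entry is therefore accompanied by its Fourier transform, and the interaction between the two produces terms with no sign. One of these can be as large as the main term at the critical density, so it has to be estimated without losing any power of $q$. This is done in lemma \ref{lem:psi}.

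We do not treat even $q$, and we have not tried to optimize $C$ or $n_0$.

\section{The small representations of the symplectic group}\label{sec:small}

Let $F=\mathbb F_q$ with $q$ odd, and let $\psi$ be a nontrivial additive character of $F$. Let $V$ be a space of dimension $2n$ with symplectic form $[\cdot,\cdot]$. Set
\[
G=Sp(V),\qquad V^\times=V\setminus\{0\},\qquad Q=q^{2n},\qquad \kappa=Q/(q-1).
\]
We write $a\ll b$ or $a=O(b)$ if $|a|\leq Cb$, and $a\lesssim b$ if $|a|\leq q^Cb$. We write $o(1)$ for a quantity that is $\lesssim q^{-cn}$. Here $C,c>0$ are absolute constants. Until section \ref{sec:construction} we assume that $n$ exceeds a suitable absolute constant. Since $q\geq 3$, every $o(1)$ is then as small as we please, uniformly in $q$.

The space $L^2(V)$ is taken with counting measure, and $G$ acts on it by $\pi(g)\delta_x=\delta_{gx}$. For an operator $X$ we set $X(y,x)=\langle X\delta_x,\delta_y\rangle$. We write $\|X\|$ for the Hilbert--Schmidt norm, and $\|X\|_\infty$ for the largest absolute value of an entry. Let $\Pi$ be the orthogonal projection onto the $G$-invariants, which are spanned by $\delta_0$ and $1_{V^\times}$. Let $\pi_0$ be the restriction of $\pi$ to $\ker\Pi$. Define
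\[
\F f(y)=q^{-n}\sum_{x\in V}\psi([x,y])f(x).
\]
Then $\F$ is a self-adjoint unitary operator commuting with $G$. Together with the dilations by $F^\times$, it generates a dihedral group $\cO$ of order $2(q-1)$.

Suppose that $s$ and $z$ are independent random vectors with distributions $u$ and $v$. The unitarity of $\F$ gives $|\E\,\psi(\lambda[s,z])|\leq q^n\|u\|\|v\|$ for $\lambda\neq0$. Hence, for every $t\in F$,
\begin{equation}\label{eq:mixing}
\bigl|\Pr([s,z]=t)-1/q\bigr|\leq q^n\|u\|\|v\|.
\end{equation}
We will often use Witt's theorem: $G$ is transitive on the linearly independent tuples with a given Gram matrix.

Given a nondegenerate quadratic space $U$, let $\omega_U$ be the restriction to $G$ of the oscillator representation of $Sp(V\otimes U)$, realized on $L^2(U^n)$. We need the following standard facts \cite{Ge,GH}.
\begin{enumerate}
\item $\omega_{U\oplus U'}=\omega_U\otimes\omega_{U'}$ and $\overline{\omega_U}=\omega_{-U}$.
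\item If $U$ is split of even dimension, the usual generators of $G$ act in three ways: by multiplication by a character of the Gram matrix of $(u_1,\dots,u_n)$, by the linear substitutions of $GL_n(F)$, and by the Fourier transform of $U^n$.
\item Let $U$ be a plane with hyperbolic basis $(e,f)$. The Fourier transform in the $e$-coordinates identifies $\omega_U$ with $\pi$, and $O(U)$ with $\cO$. A change of hyperbolic basis changes this identification by an element of $\cO$, which is a dilation if the line $Fe$ is preserved.
\end{enumerate}

The unipotent radical of the Siegel parabolic is abelian, and its characters are indexed by symmetric $n\times n$ matrices. The \emph{rank} of a representation is the largest rank of a matrix that occurs in it. Only the trivial irreducible representation has rank zero \cite{GH}. The following statement was conjectured by Gurevich and Howe and proved by Kriz \cite[Corollary 1]{Kr}. We use it only for $k=1,2$.

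\begin{theorem}\label{thm:exhaustion}
Let $0<k<n$. Every irreducible representation of $G$ of rank $k$ occurs in $\omega_U$ for some $U$ of dimension $k$.
\end{theorem}

\begin{corollary}\label{cor:small}
A nontrivial irreducible representation $\tau$ of $G$ either occurs in $\omega_U$ with $\dim U\in\{1,2\}$, or has dimension $d_\tau\gg q^{3n-3}$.
\end{corollary}

\begin{proof}
If $\tau$ has rank $k\geq3$, then it contains a whole $GL_n(F)$-orbit of characters of rank $k$. Such an orbit has size
\[
|\mathrm{Gr}(n,k)|\,|GL_k(F)|/|O^{\pm}_k(F)|\gg q^{kn-k(k-1)/2}\geq q^{3n-3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:degrees}
If $\tau$ is an irreducible constituent of $\pi_0$, with multiplicity $m_\tau$, then $m_\tau\in\{1,2\}$ and $d_\tau=m_\tau\kappa/2+O(q^n)$.
\end{lemma}

\begin{proof}
On $\ker\Pi$, the identity of $\cO$ has trace $Q-2$ and every other element has trace $O(q^n)$. Hence an irreducible representation $\sigma$ of $\cO$ has multiplicity $(\dim\sigma)\kappa/2+O(q^n)>0$. In particular $\mathbb C[\cO]$ embeds in $\operatorname{End}_G(\pi_0)$.

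On the other hand, $G$ has $2q+2$ orbits on $V\times V$. Therefore $\operatorname{End}_G(\pi_0)$ has dimension $2q-2=|\cO|$, and the embedding is onto. It follows that the multiplicity spaces of the $\sigma$ are irreducible and pairwise inequivalent under $G$.
\end{proof}

\section{The moments of certain matrix coefficients}\label{sec:moments}

Given a unitary representation $\tau$ and an operator $X$ on its space, set $\varphi_X(g)=\tr(X^*\tau(g))$. Given $A\subset G$, set $\tau(A)=\E_{g\in A}\,\tau(g)$. If $A$ has density $\alpha$, then H\"older's inequality says that
\begin{equation}\label{eq:holder}
|\tr(X^*\tau(A))|\leq\alpha^{-1/k}\|\varphi_X\|_k,
\end{equation}
where the norm is taken with respect to the uniform probability measure on $G$.

\begin{proposition}\label{prop:moments}
With notation as above:
\begin{description}
\item[i)] If $\tau=\omega_U$ and $\dim U=1$, then $\|\varphi_X\|_8\lesssim q^{-n/2}\|X\|$.
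\item[ii)] If $\tau=\omega_U$ and $U$ is an anisotropic plane, then $\|\varphi_X\|_4\lesssim q^{-n}\|X\|$.
\item[iii)] If $\tau=\pi$, $X$ commutes with $\cO$, and $X\Pi=\Pi X=0$, then
\[
\|\varphi_X\|_4^4\lesssim Q^{-2}\|X\|^4+Q^{-1}\|X\|_\infty^2\|X\|^2 .
\]
\end{description}
\end{proposition}

In case iii) we regard $\pi$ as $\omega_U$ for a hyperbolic plane $U$. Set $k=8/\dim U$ and $W=U_1\oplus\dots\oplus U_k$, where half of the $U_i$ are equal to $U$ and the others to $-U$. Then $W$ is split of dimension $8$. Let $\mathcal L$ be the set of its four-dimensional totally isotropic subspaces, with the metric $d(T,T')=4-\dim(T\cap T')$. For $T\in\mathcal L$ set $\theta_T=q^{-2n}1_{T^n}\in L^2(W^n)$. The proof of the proposition rests on two lemmas.

\begin{lemma}\label{lem:invariants}
The orthogonal projection onto the $G$-invariants of $\omega_W$ is $\sum_{T,T'}c_{T,T'}\langle\cdot,\theta_{T'}\rangle\theta_T$, with $c_{T,T'}\lesssim q^{-n\,d(T,T')}$.
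\end{lemma}

\begin{proof}
By the formulas for the generators, each $\theta_T$ is invariant. Moreover $\langle\theta_T,\theta_{T'}\rangle=q^{-n\,d(T,T')}$. Since $|\mathcal L|=\prod_{i=0}^3(1+q^i)\lesssim1$, the Gram matrix can be inverted by a Neumann series. By the triangle inequality, the $(T,T')$ entry of the $j$-th term is at most $|\mathcal L|^jq^{-n\max(j,d(T,T'))}$ in absolute value. This gives the stated bound for the inverse matrix.

It remains to see that the $\theta_T$ span the invariants. Since $\omega_W\cong\pi^{\otimes4}$, the dimension of the invariants is the number of $G$-orbits on $V^4$. An orbit is determined by the linear relations among the four vectors and by an alternating form on their span. The number of orbits is thus $\sum_r\binom4r_qq^{\binom r2}$, which equals $|\mathcal L|$ by the $q$-binomial theorem.
\end{proof}

We say that $T$ is \emph{balanced} if $T\cap U_I=0$ for some sum $U_I=\bigoplus_{i\in I}U_i$ of dimension four. Taking orthogonal complements in $T\oplus U_I=W$, we see that $T\cap U_{I^c}=0$ as well. Hence $T$ is the graph of a bijection $U_I\to U_{I^c}$. If $\dim U=1$, then every $T$ is balanced, because every subspace has a complement spanned by coordinate vectors.

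\begin{lemma}\label{lem:lagrangians}
Assume that $\dim U=2$ and that $T$ is not balanced. Then $U$ is hyperbolic, and one of the following holds.
\begin{enumerate}
\item $T\cap U_i\neq0$ for some $i$. We then call $T$ degenerate.
\item There are hyperbolic bases $(e_i,f_i)$ of the $U_i$ such that
\[
T=\Bigl\{\sum\lambda_ie_i+b\sum f_i\ \Bigm|\ \sum\lambda_i=0,\ b\in F\Bigr\}.
\]
We then call $T$ diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $U$ has an isotropic vector. Assume now that $T$ is not degenerate. For $j=2,3,4$ there is a vector $x_j+y_j\in T$ with $0\neq x_j\in U_1$ and $0\neq y_j\in U_j$. The three vectors $x_j$ are mutually orthogonal and lie in a plane, so they span a single isotropic line $Fe_1$. Then the $y_j$ are isotropic too. After rescaling, our three vectors are $e_1-e_j$.

Complete each $e_i$ to a hyperbolic basis. Exactly two members of $\mathcal L$ contain the three vectors $e_1-e_j$. They are obtained by adjoining $e_1$ or $\sum f_i$, and the first of them is degenerate.
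\end{proof}

\begin{proof}[Proof (of proposition)]
Let $Y$ be the tensor product of $k/2$ copies of $X$ and $k/2$ copies of $\overline X$, so that $|\varphi_X(g)|^k=\tr(Y^*\omega_W(g))$. By lemma \ref{lem:invariants},
\begin{equation}\label{eq:max}
\|\varphi_X\|_k^k\lesssim\max_{T,T'}\ q^{-n\,d(T,T')}\,|\langle Y\theta_{T'},\theta_T\rangle| .
\end{equation}
Let $\nu(T)$ be the maximum of $|\langle\theta_T,v_1\otimes\dots\otimes v_k\rangle|$ over unit vectors $v_i$. The functions $\theta_T$ are nonnegative. Summing first over $y$ and then over $x$, we get
\begin{equation}\label{eq:nu}
|\langle Y\theta_{T'},\theta_T\rangle|\leq\sum_{x,y}\theta_T(x)\theta_{T'}(y)\prod_i|X(x_i,y_i)|\leq\nu(T)\nu(T')\|X\|^k ,
\end{equation}
where the entries of $X$ are those of the model $L^2(U^n)$. If $T$ is balanced, then $\nu(T)\leq Q^{-1}$ by Cauchy--Schwarz. In cases i) and ii) every $T$ is balanced, so these cases are proved.

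We turn to iii). If $T$ is degenerate, then $T=\ell\oplus T_1$ for an isotropic line $\ell\subset U_i$. The $i$-th tensor factor of $\theta_T$ is then $G$-invariant, and so it is annihilated by $X$ and $X^*$ (or by their conjugates). Such $T$ contribute nothing.

If $T$ is diagonal, the partial Fourier transforms attached to the bases $(e_i,f_i)$ carry $\theta_T$ to $Q^{-1/2}\sum_{x\in V}\delta_x^{\otimes4}$. Hence $\nu(T)\leq Q^{-1/2}$. By (\ref{eq:nu}), a term of (\ref{eq:max}) is therefore at most $Q^{-2}\|X\|^4$, unless $T$ and $T'$ are both diagonal and $d(T,T')\leq1$.

In that remaining case we claim that $Fe_i'=Fe_i$ for at least two indices $i$. Otherwise $f_i'\in Fe_i$ and $e_i'\in Ff_i$ for three indices. Take a vector
\[
\sum\lambda_ie_i+b\sum f_i=\sum\lambda_i'e_i'+b'\sum f_i'\in T\cap T'.
\]
Then $b'$ determines three of the $\lambda_i$, and hence all four. It follows that $\dim(T\cap T')\leq2$, a contradiction.

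Now use the bases of $T'$ in the source and those of $T$ in the target. Since $X$ commutes with $\cO$, we obtain
\[
\langle Y\theta_{T'},\theta_T\rangle=Q^{-1}\sum_{x,y\in V}\prod_{i=1}^4X_i(x,y),
\]
where $X_i$ is $Xo_i$ or its complex conjugate, with $o_i\in\cO$. At least two of the $o_i$ are dilations. We bound those two factors by $\|X\|_\infty$ and apply Cauchy--Schwarz to the other two.
\end{proof}

\section{A trace formula for the number of products}\label{sec:trace}

Let $A_1,A_2,A_3\subset G$ have densities $\alpha_1,\alpha_2,\alpha_3$. By the Plancherel formula,
\[
\N:=\frac{\#\{(g,h)\in A_1\times A_2\mid gh\in A_3\}}{\alpha_1\alpha_2\alpha_3|G|^2}
=\sum_{\tau\in\hat G}d_\tau\tr\bigl(\tau(A_1)\tau(A_2)\tau(A_3)^*\bigr),
\]
and $\sum_\tau d_\tau\|\tau(A_i)\|^2=1/\alpha_i$. Given $A\subset G$ we set $M=\pi(A)$ and $K=M-\Pi$, and we attach the index $i$ when $A=A_i$. Observe that $M(y,x)=\Pr_{g\in A}(gx=y)$, and that
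\begin{equation}\label{eq:K}
K(y,x)=M(y,x)-\frac1{Q-1}\qquad\mbox{for $x,y\in V^\times$.}
\end{equation}

\begin{proposition}\label{prop:trace}
If $\alpha_1,\alpha_2,\alpha_3\geq\alpha\geq q^{1-n}$, then
\[
\N=1+\frac\kappa2\tr(K_1K_2K_3^*)+O\bigl((q^{1-n}/\alpha)^{3/2}\bigr)+o(1).
\]
\end{proposition}

\begin{proof}
The trivial representation contributes $1$. The constituents of $\pi_0$ contribute the second term, once $d_\tau$ is replaced by $m_\tau\kappa/2$. By lemma \ref{lem:degrees} and the Plancherel formula, $\|K_i\|^2\lesssim q^{-n}$. The replacement therefore costs $O(q^n)\prod\|K_i\|\lesssim q^{-n/2}$.

Apply (\ref{eq:holder}) and proposition \ref{prop:moments} with $X=\omega_U(A_i)$. We obtain $\|\omega_U(A_i)\|\lesssim q^{-3n/8}$ if $\dim U=1$, and $\|\omega_U(A_i)\|\lesssim q^{-3n/4}$ if $U$ is an anisotropic plane. Any collection of constituents of $\omega_U$ contributes at most $\dim\omega_U\prod_i\|\omega_U(A_i)\|$ in absolute value. This is $\lesssim q^{-n/8}$ in the first case and $\lesssim q^{-n/4}$ in the second.

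By corollary \ref{cor:small}, all the remaining $\tau$ satisfy
\[
\|\tau(A_1)\|\leq(\alpha d_\tau)^{-1/2}\ll(\alpha q^{3n-3})^{-1/2}.
\]
Cauchy--Schwarz in the other two factors bounds their total contribution by $O\bigl((\alpha^3q^{3n-3})^{-1/2}\bigr)$.
\end{proof}

\section{The case of a global set}\label{sec:global}

Given $p,s\in V^\times$, set $G(p\to s)=\{g\in G\mid gp=s\}$. From now on the word \emph{coset} refers to a set of this form. A coset has density $1/(Q-1)$, and it determines the pair $(p,s)$ up to a common scalar. We call the points $Fp$ and $Fs$ of projective space its \emph{source} and its \emph{target}. Set
\[
\rho_0=q^{-0.36n}.
\]

\begin{dfn}
A set $A\subset G$ is \emph{global} if $|A\cap c|<\rho_0|c|$ for every coset $c$.
\end{dfn}

\begin{proposition}\label{prop:global}
If $A$ is global and has density $\alpha\geq q^{1-n}$, then $\|K\|\lesssim q^{-0.68n}$. In particular, for $A_1=A_2=A_3=A$,
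\[
\N=1+O\bigl((q^{1-n}/\alpha)^{3/2}\bigr)+o(1).
\]
\end{proposition}

\begin{proof}
Set $\epsilon=q^{-1.6n}$, let $\Omega=\{(y,x)\in V^\times\times V^\times\mid M(y,x)>\epsilon\}$, and let $P$ be the matrix that agrees with $M$ on $\Omega$ and vanishes elsewhere. We will first show that
\begin{equation}\label{eq:mass}
\sum_{x,y}P(y,x)\leq q^2+1 .
\end{equation}
If this fails, there is a subset $\Omega'\subset\Omega$ on which the sum of the entries lies in $(q^2+1,q^2+2]$. Observe that $|\Omega'|\lesssim q^{1.6n}$. Let $Z(g)$ be the number of $x$ with $(gx,x)\in\Omega'$, and let $Z_3(g)$ be the number of ordered, linearly independent triples of such $x$. Then $Z\leq q^2+Z_3$, because either these $x$ lie in a plane or each of them begins an independent triple.

A uniformly random $g\in G$ maps one given independent triple to another with probability $\lesssim Q^{-3}$. Hence
\[
\E_{g\in A}Z_3\lesssim\alpha^{-1}|\Omega'|^3Q^{-3}\lesssim q^{-0.2n}.
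\]
This contradicts $\E_{g\in A}Z>q^2+1$, and proves (\ref{eq:mass}). Since $A$ is global, the entries of $P$ are at most $\rho_0/(\alpha(Q-1))\lesssim q^{-1.36n}$. Therefore $\|P\|\lesssim q^{-0.68n}$.

Now set
\[
X=(1-\Pi)(M-P-\F P\F)(1-\Pi).
\]
The matrix $P$ commutes with the dilations, so $X$ commutes with $\cO$. The row and the column of $X$ indexed by $0$ vanish. By (\ref{eq:mass}), every entry of $\F P\F$ is $\lesssim Q^{-1}$, and
\[
X(y,x)-M(y,x)+P(y,x)\lesssim Q^{-1}\qquad\mbox{for $x,y\in V^\times$.}
\]
It follows that $\|X\|_\infty\lesssim\epsilon$, and that $X(y,x)\lesssim Q^{-1}$ on $\Omega$. In particular $\tr(X^*\F P\F)=\tr(X^*P)\lesssim Q^{-1}$. From (\ref{eq:holder}) and part iii) of proposition \ref{prop:moments} we get
\[
\|X\|^2=\tr(X^*M)-2\tr(X^*P)\lesssim q^{-0.75n}\|X\|+q^{-1.05n}\|X\|^{1/2}+q^{-2n}.
\]
Thus $\|X\|\lesssim q^{-0.7n}$, and $\|K\|\leq\|X\|+2\|P\|\lesssim q^{-0.68n}$. The last assertion follows from proposition \ref{prop:trace}, because $\kappa\|K\|^3\lesssim q^{-0.04n}$.
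\end{proof}

\section{Restriction to the Jacobi group}\label{sec:jacobi}

Fix a coset $c=G(p\to s)$ and set $\Lambda_c=\pi(c)$. Let $I_c$ be the matrix whose entries are $1$ at the positions $(ts,tp)$, $t\in F^\times$, and $0$ elsewhere.

\begin{lemma}\label{lem:jacobi}
With notation as above:
\begin{description}
\item[i)] $\|\Lambda_c-\Pi-I_c-\F I_c\F\|\lesssim q^{-n}$.
\item[ii)] For every operator $X$,
\[
\E_{g\in c}\,|\tr(X^*(\pi(g)-\Lambda_c))|^2\lesssim Q^{-1}\|X\|^2 .
\]
\item[iii)] For all $u,v\in L^2(V)$,
\[
\E_{g\in c}\,|\langle(\pi(g)-\Lambda_c)u,v\rangle|^2\ll q^{2-2n}\|u\|^2\bigl(\|v\|^2+q\,\|1_{s^\perp}v\|^2\bigr).
\]
\end{description}
\end{lemma}

\begin{proof}
Write $c=g_0J$, where $J$ is the stabilizer of $p$. Then $J=Sp(V')\ltimes H$, where $V'=p^\perp/Fp$ and $H$ is the Heisenberg group. We have $\Lambda_c=\pi(g_0)\Pi_J$, where $\Pi_J$ is the projection onto the $J$-invariants.

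The group $J$ has $2q$ orbits on $V$. The $2q$ vectors $\delta_{tp}$ and $\F\delta_{tp}$, $t\in F$, are $J$-invariant, and their Gram matrix differs from the identity by at most $q^{-n}$ in each entry. Hence $\Pi_J$ differs from the sum of the corresponding rank one projections by an operator of norm $\lesssim q^{-n}$. The same holds for $\Pi$ and the two vectors $\delta_0$, $\F\delta_0$. Applying $\pi(g_0)$, we obtain i).

We will now decompose $L^2(V)$ under $J$. The orbits of $H$ are the points of $Fp$, the other cosets of $Fp$ in $p^\perp$, and the hyperplanes $[p,x]=t$ with $t\neq0$. Therefore the $H$-invariants are the orthogonal sum of the $J$-invariants and a space $L'$ of functions supported on $p^\perp$. On $L'$ the group $J$ acts through the representation $\pi_0$ of $Sp(V')$. By lemma \ref{lem:degrees}, the constituents of $L'$ have dimension $\gg q^{2n-3}$.

Let $L''$ be the orthogonal complement of the $H$-invariants. We claim that every constituent $\tau$ of $L''$ has dimension $\gg q^{2n-2}$. If the center of $H$ acts trivially, then $\tau$ contains all the $q^{2n-2}-1$ nontrivial characters of $V'$. Otherwise $\tau=\omega\otimes\sigma$, where $\omega$ is an oscillator representation of $J$, of dimension $q^{n-1}$, and $\sigma$ is an irreducible representation of $Sp(V')$.

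In this second case $\tau$ occurs in the functions on a hyperplane $[p,x]=t\neq0$, so it has a vector fixed by $Sp(V')$. Since $\omega$ has no such vector, $\sigma$ is nontrivial. Hence $\dim\sigma\geq(q^{n-1}-1)/2$, which proves the claim.

The sum of the squares of all the multiplicities is the number of $J$-orbits on $V^2$, which is $\lesssim1$. Part ii) now follows from the Schur orthogonality relations. These relations also show that
\[
\E_{j\in J}|\langle\pi(j)u',v'\rangle|^2\leq\|u'\|^2\|v'\|^2/d
\]
whenever $u',v'$ lie in a subrepresentation all of whose constituents have dimension at least $d$. We apply this to the components of $u$ and $\pi(g_0)^{-1}v$ in $L'$ and in $L''$. The component of $\pi(g_0)^{-1}v$ in $L'$ has norm at most $\|1_{s^\perp}v\|$, and iii) follows.
\end{proof}

\begin{dfn}
A \emph{piece} is a subset $B$ of a specified coset $c(B)$, with relative density $\rho(B)=|B|/|c(B)|\geq\rho_0$. A \emph{structured set} is a set given as a disjoint union of pieces whose cosets are distinct.
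\end{dfn}

Let $A$ be a structured set of density $\alpha\geq q^{1-n}$. The \emph{weight} of a piece is
\begin{equation}\label{eq:weight}
w_B=\frac{|B|}{|A|}=\frac{\rho(B)}{\alpha(Q-1)} .
\end{equation}
For the rest of the paper we set
\[
P=\sum_Bw_BI_{c(B)},\qquad P'=\F P\F,\qquad R=K-P-P' .
\]
These are real matrices, $R$ commutes with $\F$, and $0\leq P\leq M$ entry by entry. The matrices $I_{c(B)}$ have disjoint supports, so
\begin{equation}\label{eq:normP}
\|P\|^2\leq(q-1)\max_Bw_B\lesssim q^{-n}.
\end{equation}
Set $a(x)=\sum_yP(y,x)$ and $b(y)=\sum_xP(y,x)$. Thus $a(x)$ is the total weight of the pieces with source $Fx$, and $b(y)$ is the total weight of those with target $Fy$. Each of these two functions sums to $q-1$ over $V^\times$.

\begin{corollary}\label{cor:R}
$\|R\|\lesssim q^{-0.82n}$.
\end{corollary}

\begin{proof}
Cauchy--Schwarz and part ii) of lemma \ref{lem:jacobi} give
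\[
\|\pi(B)-\Lambda_{c(B)}\|\lesssim\rho_0^{-1/2}q^{-n}=q^{-0.82n}.
\]
Combine this with part i), and average with the weights $w_B$.
\end{proof}

\section{The products of structured sets}\label{sec:structured}

Throughout this section $A_1,A_2,A_3$ are structured sets of density at least $\alpha\geq q^{1-n}$. We assume that no target carries much weight:
\begin{equation}\label{eq:targets}
\max b_i\lesssim q^{-0.45n},\qquad i=1,2,3 .
\end{equation}
Given a number $\rho\geq\rho_0$, we say that $A_i$ is \emph{thick} if $\rho(B)\geq\rho$ for all its pieces, and \emph{thin} if $\rho(B)\leq\rho$ for all its pieces. The goal of the section is the following estimate.

\begin{proposition}\label{prop:structured}
Assume that one of the following conditions holds for some $\rho\geq\rho_0$.
\begin{enumerate}
\item $A_2$ is thick, $A_1$ and $A_3$ are thin, and $\max a_2\leq1/4$.
\item $A_1$ is thick, $A_2$ and $A_3$ are thin, and all the pieces of the three sets have the same source.
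\end{enumerate}
Then $\N\geq3/4-O(q^{1-n}/\alpha)-o(1)$.
\end{proposition}

We will first reduce the trace in proposition \ref{prop:trace} to two terms, and then estimate each of them. Fix a set $\mathcal P\subset V^\times$ of representatives of the lines, and define
\[
\gamma(x,x')=\sum_{y,y'}P_1(y,x)P_3(y',x')\psi([y,y'])=q^n(P_3^*\F P_1)(x',x).
\]
Observe that $\gamma(tx,t^{-1}x')=\gamma(x,x')$ for $t\in F^\times$. Since $|\gamma(x,x')|\leq a_1(x)a_3(x')$,
\begin{equation}\label{eq:gammaL1}
\sum_{x\in V^\times,\ x'\in\mathcal P}|\gamma(x,x')|\leq q-1 .
\end{equation}
For a coset $c$ with source $Fp$, set
\[
\Psi_c(h)=\sum_{x\in V^\times}\ \sum_{x'\in\mathcal P\setminus Fp}\gamma(x,x')\psi([hx',x]).
\]
Finally, let $\Psi=\E_{h\in A_2}\Psi_{c(h)}(h)$, where $c(h)$ is the coset of the piece that contains $h$.

\begin{lemma}\label{lem:expansion}
$\N\geq1+\kappa\tr(K_1P_2P_3^*)-|\Psi|-O(q^{1-n}/\alpha)-o(1)$.
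\end{lemma}

\begin{proof}
Substitute $K_i=P_i+P_i'+R_i$ in $\frac\kappa2\tr(K_1K_2K_3^*)$. By (\ref{eq:normP}) and corollary \ref{cor:R}, a term with at least two factors $R$ is $\lesssim q^{2n-1.64n-0.5n}=o(1)$. Conjugation by $\F$ exchanges $P_i$ with $P_i'$ and fixes $R_i$, so the other terms are equal in pairs. Their sum is $\kappa$ times
\begin{align*}
&\tr(K_1P_2P_3^*)+\tr\bigl(P_1(K_2-P_2)P_3^*\bigr)+\tr\bigl(P_1P_2(K_3-P_3)^*\bigr)\\
&\qquad+\tr(P_1P_2'R_3^*)+\tr(R_1P_2P_3'^*)+\tr(P_1R_2P_3'^*).
\end{align*}

By (\ref{eq:K}), the entries of $K_i-P_i$ on $V^\times\times V^\times$ are at least $-1/(Q-1)$. Hence the second and third traces are at least
\[
-\frac1{Q-1}\sum_yb_1(y)b_3(y)\qquad\mbox{and}\qquad-\frac1{Q-1}\sum_ya_1(y)b_2(y),
\]
respectively. After multiplication by $\kappa$, both of these bounds are $o(1)$, by (\ref{eq:targets}).

Next, $|(P_1\F P_2)(z,x)|\leq q^{-n}b_1(z)a_2(x)$, so $\|P_1\F P_2\|\lesssim q^{-1.225n}$. In the same way $\|P_2\F P_3^*\|\lesssim q^{-1.225n}$. The fourth and fifth traces therefore contribute $\lesssim q^{2n-1.225n-0.82n}=o(1)$.

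It remains to show that the sixth trace contributes $\Psi+o(1)$. By the definition of $\gamma$,
\[
\kappa\tr(P_1R_2P_3'^*)=\kappa\tr(R_2\F P_3^*\F P_1)=\frac{q^n}{q-1}\sum_{x,x'\in V^\times}\gamma(x,x')(R_2\F)(x,x').
\]
Now $R_2$ is the average over $h\in A_2$ of $\pi(h)-\Pi-I_c-\F I_c\F$, where $c=c(h)=G(p\to s)$. For $x,x'\in V^\times$ we have
\begin{align*}
q^n(\pi(h)\F)(x,x')&=\psi([hx',x]), & q^n(\F I_c)(x,x')&=1_{Fp}(x')\psi([hx',x]),\\
q^n(\Pi\F)(x,x')&=-1/(Q-1), & q^n(I_c\F)(x,x')&=1_{Fs}(x)\psi([hx',x]).
\end{align*}
All four expressions are invariant under $(x,x')\mapsto(tx,t^{-1}x')$. We may thus restrict $x'$ to $\mathcal P$ and drop the factor $1/(q-1)$. The first row then gives $\Psi$. By (\ref{eq:gammaL1}), the second row gives at most
\[
\frac{q-1}{Q-1}+\sum_xa_1(x)b_2(x)=o(1)
\]
in absolute value. The lemma now follows from proposition \ref{prop:trace}.
\end{proof}

\begin{lemma}\label{lem:psi}
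If $A_2$ is thick and $A_1,A_3$ are thin, then $|\Psi|\leq O(q^{1-n}/\alpha)+o(1)$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and the thickness of $A_2$,
\begin{equation}\label{eq:psiCS}
|\Psi|^2\leq\rho^{-1}\sum_Bw_B\,\E_{h\in c(B)}|\Psi_{c(B)}(h)|^2,
\end{equation}
where $B$ runs over the pieces of $A_2$. Fix $c=G(p\to s)$ and expand the square. We have to estimate the correlations
\[
\Gamma=\E_{h\in c}\,\psi\bigl([hx_1',x_1]-[hx_2',x_2]\bigr),\qquad x_1',x_2'\in\mathcal P\setminus Fp .
\]

For fixed $x_1,x_2$, the pieces with $s\in\spn(x_1,x_2)$ have total weight at most $(q+1)\max b_2$. By (\ref{eq:gammaL1}) and (\ref{eq:targets}), all such terms together contribute $\lesssim\rho_0^{-1}q^{-0.45n}=o(1)$ to (\ref{eq:psiCS}). We may therefore assume that $s\notin\spn(x_1,x_2)$. By Witt's theorem, $z=hx_1'$ is uniformly distributed on the hyperplane $[s,z]=[p,x_1']$, with the points of $Fs$ removed.

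Suppose first that $p,x_1',x_2'$ are independent. Given $z$, the vector $hx_2'$ is uniform on a translate of $\spn(s,z)^\perp$, with the points of $\spn(s,z)$ removed. The average of $\psi([\cdot,x_2])$ over the full translate vanishes unless $x_2\in\spn(s,z)$. That event forces $z\in\spn(s,x_2)$, and so it has probability $\lesssim Q^{-1}$. Hence $\Gamma\lesssim Q^{-1}$.

Suppose next that $x_2'=\lambda x_1'+tp$, where necessarily $\lambda\neq0$. Then $|\Gamma|=|\E\,\psi([z,x_1-\lambda x_2])|$. This is $\lesssim Q^{-1}$ unless $x_1-\lambda x_2\in Fs$, that is, unless $x_1=\lambda x_2$.

The terms with $\Gamma\lesssim Q^{-1}$ contribute $o(1)$ to (\ref{eq:psiCS}). In the remaining terms, a given pair $(x_1,x_1')$ is matched with at most $q$ pairs $(x_2,x_2')$, one for each line in $\spn(p,x_1')$ other than $Fp$. The matching is symmetric, so
\[
|\Psi|^2\leq\rho^{-1}q\sum_{x\in V^\times,\ x'\in\mathcal P}|\gamma(x,x')|^2+o(1).
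\]
Since $A_1$ and $A_3$ are thin, (\ref{eq:weight}) and (\ref{eq:normP}) give
\[
\sum_{x\in V^\times,\ x'\in\mathcal P}|\gamma(x,x')|^2=\kappa\|P_3^*\F P_1\|^2\leq\kappa\|P_1\|^2\|P_3\|^2\ll\frac{q\rho^2}{\alpha^2Q}.
\]
As $\rho\leq1$, we conclude that $|\Psi|^2\leq O(q^{2-2n}/\alpha^2)+o(1)$.
\end{proof}

\begin{lemma}\label{lem:onesource}
Under condition 2 of the proposition, $\Psi=0$ and
\[
\kappa\tr(K_1P_2P_3^*)\geq-O(q^{1-n}/\alpha)-o(1).
\]
\end{lemma}

\begin{proof}
Let $Fp$ be the common source. Then $\gamma(x,x')=0$ unless $x'\in Fp$, and hence $\Psi=0$.

Set $u_i=P_i\delta_p$. This is a probability distribution on $V^\times$, and $u_i(s)$ is the weight of the piece of $A_i$ in $G(p\to s)$. By (\ref{eq:weight}),
\begin{equation}\label{eq:u}
\|u_i\|^2\leq\max u_i\ll\frac1{\alpha Q}\quad\mbox{for all $i$},\qquad\max u_i\ll\frac\rho{\alpha Q}\quad\mbox{for $i=2,3$}.
\end{equation}
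Since $K_1$, $P_2$ and $P_3$ commute with the dilations,
\begin{equation}\label{eq:onesource}
\kappa\tr(K_1P_2P_3^*)=Q\langle K_1u_2,u_3\rangle=Q\,\E_{g\in A_1}\langle\pi(g)u_2,u_3\rangle-\frac Q{Q-1}.
\end{equation}
Let $s,y,z$ be independent, with distributions $u_1,u_2,u_3$. For $g\in A_1$ write $\pi(g)=\Lambda_{c(g)}+(\pi(g)-\Lambda_{c(g)})$.

A random element of $G(p\to s)$ sends $y\notin Fp$ to a uniformly distributed point of $\{z'\notin Fs\mid[s,z']=[p,y]\}$. This set has at most $q^{2n-1}$ elements. Therefore the first summand contributes at least
\[
q\Pr\bigl([s,z]=[p,y],\ y\notin Fp,\ z\notin Fs\bigr)\geq1-O(q^{1-n}/\alpha)-o(1)
\]
to (\ref{eq:onesource}). Here we have used (\ref{eq:mixing}), (\ref{eq:u}) and (\ref{eq:targets}).

For the second summand we use Cauchy--Schwarz, the thickness of $A_1$, and part iii) of lemma \ref{lem:jacobi}. Since $\|1_{s^\perp}u_3\|^2\leq(\max u_3)\,u_3(s^\perp)$, we obtain
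\[
\bigl|\E_{g\in A_1}\langle(\pi(g)-\Lambda_{c(g)})u_2,u_3\rangle\bigr|^2\ll\rho^{-1}q^{2-2n}\Bigl(\frac\rho{\alpha Q}\Bigr)^2\bigl(1+q\Pr([s,z]=0)\bigr).
\]
By (\ref{eq:mixing}), $q\Pr([s,z]=0)\leq1+O(q^{1-n}/\alpha)\ll1$. The second summand thus contributes $O(q^{1-n}/\alpha)$ to (\ref{eq:onesource}), and the lemma follows.
\end{proof}

\begin{proof}[Proof (of proposition)]
Under condition 2, combine lemmas \ref{lem:expansion} and \ref{lem:onesource}. Under condition 1, equation (\ref{eq:K}) gives
\[
\kappa\tr(K_1P_2P_3^*)\geq-\frac\kappa{Q-1}\sum_xa_2(x)a_3(x)\geq-\frac14-o(1),
\]
and we combine this with lemmas \ref{lem:expansion} and \ref{lem:psi}.
\end{proof}

\section{The upper bound}\label{sec:main}

We now have everything needed to count the solutions in an arbitrary set.

\begin{proof}[Proof (of theorem \ref{thm:B})]
Let $A$ have density $\alpha\geq Cq^{1-n}$, where $C$ is large. We will find subsets $A_1,A_2,A_3$ of $A$, or of $A^{-1}$, each of density at least $\alpha/180$, for which $\N\geq1/2$. This is enough, because $A$ and $A^{-1}$ contain the same number of solutions.

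As long as what is left of $A$ has relative density at least $\rho_0$ in some coset, remove its intersection with that coset. The process ends with a partition of $A$ into a global set $A_0$ and a family of pieces in distinct cosets. If $|A_0|\geq|A|/2$, take $A_1=A_2=A_3=A_0$ and apply proposition \ref{prop:global}.

Assume instead that the pieces cover at least half of $A$. Call $|B|/|A|$ the \emph{mass} of a piece $B$. Each mass is $\lesssim q^{-n}$. Call a source, or a target, \emph{popular} if its pieces have total mass greater than $q^{-0.45n}$. There are at most $q^{0.45n}$ popular sources and at most as many popular targets. Each pair of a source and a target belongs to $q-1$ cosets. Hence the pieces whose source and target are both popular have total mass $\lesssim q^{-0.1n}$.

Inversion exchanges sources and targets. After replacing $A$ by $A^{-1}$ if necessary, we may therefore assume that the family $\mathcal B$ of pieces with an unpopular target has mass at least $1/5$. Every subfamily of $\mathcal B$ with mass at least $1/180$ satisfies (\ref{eq:targets}).

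Any family of pieces of mass at least $1/60$ can be split into a thick part and a thin part, for some $\rho\geq\rho_0$, each having at least a third of the mass. To do so, order the pieces by $\rho(B)$ and cut the list near the middle of its mass. We distinguish two cases.

Suppose that some source carries mass at least $1/60$ in $\mathcal B$. Split the pieces of $\mathcal B$ with that source. Let $A_1$ be the thick part, and let $A_2=A_3$ be the thin part. Then condition 2 of proposition \ref{prop:structured} holds.

Suppose that no source does. Split all of $\mathcal B$. Let $A_2$ be the thick part, and let $A_1=A_3$ be the thin part. Then $\max a_2\leq15/60=1/4$, and condition 1 holds.

In both cases $\N\geq3/4-O(1/C)-o(1)$. This is at least $1/2$ once $C$ and $n_0$ are large enough.
\end{proof}

\section{The construction of a large product-free set}\label{sec:construction}

Kedlaya's sets consist of elements that move a point $p$ into a set $S$ and move $S$ off itself. We will allow $S$ to meet its translate, and choose $S$ so that the intersection can be excluded at the cost of a constant factor.

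\begin{proof}[Proof (of theorem \ref{thm:C})]
Let $L\subset V$ be an isotropic subspace of dimension $n-1$, set $S=L^\perp$, and fix $p\in S\setminus L$. Define
\[
G_1=\{g\in G\mid gp\in S\setminus(L\cup Fp),\quad gL\cap L=0,\quad g^2p\notin S\}.
\]
If $g\in G_1$, then $S\cap g^{-1}S=(L+g^{-1}L)^\perp$ is a plane containing $p$. We can therefore attach to $g$ two points of the projective space of $S/Fp$, namely
\[
\sigma_1(g)=\spn(p,gp)/Fp,\qquad\sigma_2(g)=(S\cap g^{-1}S)/Fp .
\]
They are distinct, because $g^2p\notin S$. Given a subset $\Sigma$ of this projective space, set
\[
A_\Sigma=\{g\in G_1\mid\sigma_1(g)\in\Sigma,\ \sigma_2(g)\notin\Sigma\}.
\]
Observe that $A_\Sigma=-A_\Sigma$. If $g,h,gh\in A_\Sigma$, then $hp$ lies in $S\cap g^{-1}S$ and not in $Fp$. This gives $\sigma_1(h)=\sigma_2(g)$, which is impossible. Hence $A_\Sigma$ is product-free. Choosing $\Sigma$ uniformly at random, we see that $|A_\Sigma|\geq|G_1|/4$ for some $\Sigma$.

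It remains to estimate $|G_1|$. The first condition in its definition holds with probability
\[
\frac{q^{n+1}-q^{n-1}-q+1}{q^{2n}-1}\geq q^{1-n}(1-q^{-2}-q^{-n}).
\]
Condition on $gp=s$, for an admissible $s$. Every nonzero vector of $L$ lies in $p^\perp\setminus Fp$, and so it is mapped uniformly to $s^\perp\setminus Fs$. The expected number of lines in $gL\cap L$ is therefore
\[
\frac{(q^{n-1}-1)^2}{(q-1)(q^{2n-1}-q)}<\frac1{q(q-1)}\leq\frac16 .
\]
The vector $g^2p=gs$ is uniform on a set with at least $q^{2n-1}-q$ elements. It lies in $S$ with probability at most $q^{n+1}/(q^{2n-1}-q)$, which is less than $1/26$ for $n\geq5$. Altogether,
\[
\frac{|A_\Sigma|}{|G|}\geq\frac14\Bigl(1-\frac19-\frac1{243}\Bigr)\Bigl(1-\frac16-\frac1{26}\Bigr)q^{1-n}>\frac16\,q^{1-n}.\qedhere
\]
\end{proof}

Since $A_\Sigma=-A_\Sigma$, its image in $PSp_{2n}(q)$ is product-free and has the same density. Together with theorem \ref{thm:B}, this proves theorem \ref{thm:A}.

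\end{document}
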